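# The threshold problem for the Shannon capacity of a graph is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether the Shannon capacity of a finite graph exceeds a given integer. This answers a question of Alon and Lubetzky. The threshold can be a fixed constant, equal to the independence number of the input graph. So it is undecidable whether block coding helps at all in zero-error communication. It is also undecidable whether a conversion rate in Fritz's ordered commutative monoid of graphs exceeds 1.

## 1. Introduction

The Shannon capacity [Sh] of a finite graph $G$ is
$$\Theta(G)=\sup_n\alpha(G^{\boxtimes n})^{1/n},$$
where $\alpha$ is the independence number and $\boxtimes$ is the strong product. It is the main example of a conversion rate in Fritz's theory of resource convertibility [F, §8]. His rate formula expresses $\Theta$ as an infimum over multiplicative monotones. Zuiddam [Z] sharpened this to a minimum over the asymptotic spectrum of graphs. These dualities raise the question of whether such rates can be determined effectively.

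**Previous results.** Lovász [L] and Haemers [H] gave computable upper bounds on $\Theta$. Alon and Lubetzky [AL] showed that no fixed number of powers approximates $\Theta$. They noted that not even NP-hardness was known, and asked whether it is decidable that $\Theta(G)$ exceeds a given value. This was still described as a major open problem in July 2026 [IRCR].

Negative results were known for other models. Boche and Deppe [BD] treat channels specified by computable real transition probabilities, and leave the graph problem open. Bhattacharyya, Mehta and Zhao [BMZ] treat a restricted one-shot entanglement-assisted capacity of classical–quantum channels.

**New results.**

**Theorem 1.** *There is an integer $k_0$ such that the set of finite graphs $G$ with $\alpha(G)=k_0$ and $\Theta(G)>k_0$ is many-one complete among recursively enumerable (r.e.) sets. In particular, it is undecidable.*

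**Corollary.**

1. *It is undecidable whether $R_{\max}(\mathcal G\to\mathcal K_{k_0})>1$ in Fritz's monoid of graphs.*
2. *Among graphs with $\Theta(G)>\alpha(G)$, the least $n$ with $\alpha(G^{\boxtimes n})>\alpha(G)^n$ has no computable bound in terms of $|V(G)|$.*
3. *For every consistent, recursively axiomatized extension of Peano arithmetic, there is a graph for which $\Theta(G)=\alpha(G)$ is true but unprovable.*

The constant $k_0$ is enormous. The theorem concerns exact thresholds, and does not settle whether $\Theta$ can be approximated by an algorithm.

**Results used.** We use three published facts.

- **(K)** For every r.e. set $S\subseteq\mathbb N$ there are a finitely presented solvable group and a computable sequence of words $w_n$ such that $w_n=1$ if and only if $n\in S$ ([Kh], [KMS]; see [Sl, Theorem 6.1]).
- **(S)** The group $\mathrm{SL}_5(\mathbb F_3)$ is perfect, and each of its central extensions splits (Steinberg; see [Mi, §§5, 9]). Perfectness makes the splitting unique.
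- **(A)** Virtually solvable groups are amenable: for every finite subset $\Sigma$ and every $\epsilon>0$ there is a finite nonempty $\Phi$ with $|\Sigma\Phi|\le(1+\epsilon)|\Phi|$.

**Method and credit.** A proof that a group word is trivial yields a violation of a Haemers-type rank inequality. Such a violation gives a good code, but only with the help of an auxiliary graph whose size depends on the length of the proof. The main work is to remove this dependence. We show that a violation of size $2^n$ yields a new proof of length $O(n^{1/4})$. Iterating reaches a violation of bounded size, so one fixed auxiliary graph suffices.

Several ingredients have known sources.

- Weighted exclusivity graphs are used as in [AFLS].
- Lemma 3 uses Mermin's square [Me]. The encoding of conjugation by commuting involutions, and the use of (K), follow ideas of Slofstra [Sl].
- The constant-sum trick in §4 is familiar from Sperner capacity [CFGLS].
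- Lemma 5 is a standard kind of argument for Steinberg groups; compare [KM].
- Alternating compression with amplification is inspired by [D] and [JNVWY].

## 2. Weighted graphs and observables

Throughout, $\mathbb F=\mathbb F_3=\{0,\pm1\}$.

### 2.1 Packings

A *weighted graph* $X$ is a finite simple graph with positive rational vertex weights $p(v)$. Adjacency in $X$ is written $v\perp v'$ and means "distinguishable". Fix an infinite set of *sites*.

- A *tile* is a map from a finite set of sites to $V(X)$. Its weight is the product of the weights of its values.
- Two tiles are *exclusive* if their values at some common site are adjacent.
- A *packing* is a finite set of pairwise exclusive tiles. Its weight $w$ is the sum of their weights.
- $X$ is *consistent* if every packing has weight at most 1.
- A *test* is a packing of weight exactly 1, viewed as a probability space. The *trivial test* consists of the empty tile.
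- An *event* is a subset of a test. Two events are *orthogonal* if they are disjoint and their union is an event.

Let $H_m$ be the weighted graph whose vertices are the rank-one idempotents in $M_m(\mathbb F)$, each of weight $1/m$, with $e\perp e'$ when $ee'=e'e=0$. Thus $H_1$ is one vertex of weight 1.

**Lemma 1.** *Suppose $X$ contains $H_1$ and every $kp(v)$ is an integer. Let $G$ have $kp(v)$ copies of each vertex $v$. Declare distinct copies of $v$ and $v'$ nonadjacent exactly when $v=v'$ or $v\perp v'$. Then $\Theta(G)\le k$ if and only if $X$ is consistent.*

*Proof.* Pad the tiles of a packing with the vertex of $H_1$, so that they share a domain of $n$ sites. The set of all lifts of these tiles is independent in $G^{\boxtimes n}$. Its size is $k^n$ times the weight of the packing.

Conversely, let $C$ be independent in $G^{\boxtimes n}$. For each coordinate and each $v$, independently select a uniformly random copy of $v$. The words of $C$ that use only selected copies form a packing, of expected weight $|C|/k^n$. ∎

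From here to the end of §7, **$X$ is consistent and contains $H_{40}$.**

### 2.2 Observables

An *observable* is a pair $(T,\varphi)$, where $T$ is a test and $\varphi:T\to\mathbb F$. Write $(T,\varphi)\approx(T',\varphi')$ if $t\in T$ and $t'\in T'$ are exclusive whenever $\varphi(t)\ne\varphi'(t')$. This relation is reflexive and symmetric. We never assume that it is transitive.

Observables are *jointly measured* on a test $T$ if each is $\approx$ to a specified function on $T$.

**Lemma 2.** *If $(T,\varphi)\approx(T',\varphi')$, then $\{\varphi=a\}\cup\{\varphi'\ne a\}$ is a test for every $a$. In particular, the two observables have the same distribution.*

*Proof.* This set and $\{\varphi\ne a\}\cup\{\varphi'=a\}$ are packings whose weights sum to 2. By consistency, both have weight 1. ∎

We use four constructions. Their stated properties follow directly from the definitions.

**Refinement.** Extending tiles preserves exclusivity. So $\approx$ survives if a test is replaced by one whose tiles extend the old tiles and keep their values.

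**Tensor product.** For observables on disjoint sets of sites, $a\otimes b$ is the product of their values on the product test. This operation preserves $\approx$. Two jointly measured families on disjoint sites are jointly measured together.

**Control.** Let $S$ be a test. For $s\in S$, let $a_s=(T_s,\varphi_s)$ use only sites not used by $S$. The observable $\bigoplus_s a_s$ has tiles $s\cup t$ for $t\in T_s$, with values $\varphi_s(t)$. Informally, we measure $S$ and then $a_s$. If $a_s\approx a'_s$ for all $s$, then $\bigoplus a_s\approx\bigoplus a'_s$. If $a\approx a_s$ for all $s$, then $a\approx\bigoplus a_s$.

**Matrices.** Fix an eigenbasis for each diagonalizable matrix in $M_{40}(\mathbb F)$. On any site, its rank-one idempotents form a test, and its eigenvalues define an observable. Idempotents taken from eigenbases of the same matrix annihilate each other if their eigenvalues differ. Hence commuting diagonalizable matrices on one site are jointly measured in a common eigenbasis.

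### 2.3 Schemes

Schemes record which finitely many relations a computation uses.

A *scheme* $\Pi$ consists of finitely many variables and finitely many *contexts* $(I,S)$. Here $I$ is a set of variables and $\emptyset\ne S\subseteq\mathbb F^I$. We always include the *empty context*, with $I=\emptyset$, and a *singleton context* $(\{a\},\mathbb F)$ for each variable $a$.

A *realization* assigns an observable to each variable. To each context it assigns a test that jointly measures the variables of $I$, with values in $S$. A singleton context uses the observable's own test, and the empty context uses the trivial test.

The ring $R(\Pi)$ is the free associative unital $\mathbb F$-algebra on the variables, modulo all polynomials in the variables of a context $(I,S)$ that vanish on $S$. In particular, the variables of a context commute, and there is a natural map $\mathbb F^S\to R(\Pi)$.

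To *impose an equation* is to add the context formed by its variables and its solution set in $\mathbb F^I$. The equation is *valid* for given observables if that context can be realized. A commutation equation is valid for any two jointly measured observables.

Controlling realizations of one scheme by a test on other sites gives a realization of that scheme. Call a scheme *multiplicative* if each $S$ is closed under coordinatewise products. This holds if all imposed equations equate two words. Tensoring realizations of a multiplicative scheme on disjoint sites gives a realization of that scheme.

## 3. The descent

A *sign* is an observable with values $\pm1$. Let $\mathbf 1$ be the constant 1 on the trivial test.

A *step* takes a word in signs and replaces a subword $u$ by a word $v$, where $u$ and $v$ each have one or two letters. The step comes with a test jointly measuring the letters of $u$ and $v$. Its *error* is the probability, on that test, that their products differ. Steps are reversible.

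A *derivation* is a sequence of steps from the word $\mathbf 1$ to a one-letter word $z$. Its *length* is the number of steps. Its *gain* is $\Pr[z=-1]$ minus the sum of the errors.

**Theorem 2.** *There is an absolute constant $m_0\ge40$ such that, in a consistent weighted graph containing $H_1,\dots,H_{m_0}$, no derivation has gain at least $1/4$.*

A *configuration* is a finite family $(e_x,u_x,\lambda_x)_{x\in I}$ of events $e_x$, vectors $u_x\in\mathbb F^d$ and functionals $\lambda_x$ on $\mathbb F^d$, such that:

- $\lambda_x(u_x)=1$ for all $x$;
- for $x\ne y$, either $\lambda_x(u_y)=0$ or $e_x,e_y$ are orthogonal.

Its *size* is $\max(|I|,d)$ and its *ratio* is $\sum_xw(e_x)/d$.

**Proposition A.** *For every $\rho$ there is $\ell_1$, independent of $X$, with the following property. If $\ell\ge\ell_1$, a derivation of length at most $\ell$ and gain at least $1/4$ yields a configuration of size at most $2^{\ell^3}$ and ratio at least $\rho$.*

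**Proposition B.** *There are absolute constants $\rho>1$ and $C$ with the following property. If $n=16^L$ with $L\ge1$, a configuration of size at most $2^n$ and ratio at least $\rho$ yields a derivation of length at most $Cn^{1/4}$ and gain at least $1/4$.*

*Proof of Theorem 2.* Choose $\ell_0\ge\max(2,\ell_1(\rho))$ such that $2C\ell^{3/4}<\ell$ for all $\ell\ge\ell_0$. Put $m_0=2^{\ell_0^3}$.

Suppose some derivation has gain at least $1/4$, and let $\ell$ be the least length of one. If $\ell\ge\ell_0$, apply Proposition A, and then Proposition B with $\ell^3\le n\le16\ell^3$. This gives such a derivation of length at most $2C\ell^{3/4}<\ell$. Hence $\ell<\ell_0$.

Proposition A, applied with $\ell_0$, now gives a configuration with $d\le m_0$ and ratio greater than 1. On one fresh site, append the vertex $u_x\lambda_x$ of $H_d$ to every tile of $e_x$. If $x\neq y$ and $e_x,e_y$ are not orthogonal, then $\lambda_x(u_y)=\lambda_y(u_x)=0$, so the appended vertices are adjacent. We obtain a packing whose weight is the ratio. This contradicts consistency. ∎

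## 4. Proof of Proposition A

**The diagram.** Start with a vertex $o$ and a loop labelled $\mathbf 1$, and call this step 0. The current word is read along a closed walk at $o$. For a step $u\to v$, attach a new directed path labelled $v$ between the endpoints of the path labelled $u$. The last edge attached is a loop at $o$ labelled $z$.

Let $V$ and $E$ be the resulting vertex and edge sets. The number of steps, including step 0, is $|E|-|V|+1$.

Subdivide each edge $e$ at a midpoint into a tail half $e^-$ and a head half $e^+$. Use the half-edges as a basis of $\mathbb F^D$, where $D=2|E|\le6\ell$. For $\nu\in V$, $e\in E$ and $\beta=\pm1$, define
$$\lambda_\nu(\gamma)=\sum_{\mathrm{tail}(e)=\nu}\gamma(e^-)-\sum_{\mathrm{head}(e)=\nu}\gamma(e^+),\qquad \lambda_{e,\beta}(\gamma)=\gamma(e^+)-\beta\gamma(e^-).$$

A directed path with a value $\pm1$ on each edge has a *flow* in $\mathbb F^D$. The flow is 1 on the first half-edge, and is multiplied by the edge's value at each midpoint.

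**A triangular system.** Fix a spanning tree of the subdivided diagram, rooted at $o$. Define the following items.

| Item | Event | Vector | Functional |
|---|---|---|---|
| Face: a step, with values for its letters giving equal products | Tiles of the step's test with those values | Flow of new path minus flow of old path | Coordinate $e^-$ of the first new edge |
| Root | $z=-1$ | Flow of the last loop with value $-1$ | $\lambda_o$ |
| Vertex $\nu\ne o$ | Trivial test | Half-edge from $\nu$ to its parent | $\lambda_\nu$ |
| Midpoint of $e$, with value $\beta$ | The label of $e$ equals $\beta$ | Half-edge from the midpoint to its parent | $\lambda_{e,\beta}$ |

Step 0 has one face item, with the trivial test, value $+1$ and no old path.

List the face items chronologically, then the root item, and then the remaining items with parents before children. Each functional is nonzero on its own vector; for the root the value is 2. Rescale the functionals so that these values are 1. We claim that
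$$a\text{ precedes }b\quad\Longrightarrow\quad\lambda_b(u_a)=0\ \text{ or }\ e_a,e_b\text{ are orthogonal.}\tag{1}$$

This follows from five observations.

- Distinct items of the same step, or of the same midpoint, have orthogonal events.
- A face functional vanishes on the vectors of earlier steps, since its edge is new.
- Every $\lambda_\nu$ vanishes on every face vector, since the two products agree. For $\nu\ne o$ it also vanishes on the root vector.
- $\lambda_{e,\beta}$ vanishes on a face or root vector unless that item gives $e$ the value $-\beta$. In that case the events are orthogonal by Lemma 2.
- The vector of a vertex or midpoint item meets only that node and its parent.

There are at most $20\ell$ items. The total weight of their events is
$$(|E|-|V|+1-\text{errors})+\Pr[z=-1]+(|V|-1)+|E|\ \ge\ D+\tfrac14.$$

**Making it diagonal.** Number the items in order and put $r=\ell^2$. To an $r$-tuple of items assign the tensor product of their vectors and the tensor product of their functionals. Also assign the product of their events, taken on $r$ disjoint copies of all sites involved.

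If two tuples have orthogonal events in one coordinate, their product events are orthogonal. To see this, first measure a test containing both events in that coordinate. Then choose the other tests according to which event occurred.

Keep only the tuples whose item numbers have a given sum, choosing the sum that maximizes total weight. If $x\ne y$ have the same sum, then $y_s<x_s$ for some $s$. So (1) shows that these tuples form a configuration. Its size is at most $(20\ell)^{\ell^2}$, and its ratio is at least
$$\frac{(1+1/(24\ell))^{\ell^2}}{20\ell^3}.$$
Both bounds are as required for large $\ell$. ∎

## 5. From ring identities to group identities

Group identities survive tensor powers, whereas general ring identities do not. This section converts ring identities into group identities.

### 5.1 Commuting involutions

For a group $\Delta$, let $K(\Delta)$ have a generator $\langle g\rangle$ for each $g$ with $g^2=1$. Its relations are $\langle g\rangle\langle h\rangle=\langle gh\rangle$ for commuting $g,h$. A *Klein triple* is the set of nonidentity elements of a Klein four-group.

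Let $S_4$ permute $\{0,1\}^2$. For $t\in\Delta$ and $A\subseteq\{0,1\}^2$, let $t_A\in\Delta\wr S_4$ be $t$ in the coordinates of $A$ and 1 elsewhere. Fix $A=\{00,10\}$, with complement $A'$.

**Lemma 3.** *If $s,t\in\Delta$ have order 2, then in $K(\Delta\wr S_4)$,*
$$\langle s_A\rangle\langle t_A\rangle\langle s_A\rangle=\langle(sts)_A\rangle.$$
*This follows from the relations of 21 Klein triples, given by fixed formulas in $s$, $t$ and $S_4$.*

*Proof.* Let $\pi$ flip the second bit and $\pi'$ the first. Put $u=t_A$, $u'=t_{A'}$, $v=t_{\{00,01\}}$ and $m=\pi\pi'u'v$. The following are Klein triples:
$$\{\pi',u,\pi'u\},\quad\{\pi,v,\pi v\},\quad\{\pi'u,\pi v,m\},$$
$$\{\pi,\pi',\pi\pi'\},\quad\{u',v,u'v\},\quad\{\pi\pi',u'v,m\}.$$
The two rows give $\langle\pi'\rangle\langle u\rangle\langle\pi\rangle\langle v\rangle=\langle m\rangle=\langle\pi'\rangle\langle\pi\rangle\langle u'\rangle\langle v\rangle$. Hence
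$$\langle t_A\rangle=\langle\pi\rangle\langle t_{A'}\rangle\langle\pi\rangle.\tag{2}$$
The same holds for $s$.

Conjugate the six triples for $t$ by $s_A$. This gives $\langle(sts)_A\rangle=\langle\tau\rangle\langle t_{A'}\rangle\langle\tau\rangle$, where $\tau=s_As_{A'}\pi$. Two more triples, with (2) for $s$, give
$$\langle\tau\rangle=\langle s_A\rangle\langle s_{A'}\rangle\langle\pi\rangle=\langle s_A\rangle\langle\pi\rangle\langle s_A\rangle.$$
A last triple shows that $\langle s_A\rangle$ commutes with $\langle t_{A'}\rangle$. Substitute for $\langle\tau\rangle$ and use (2). ∎

Let $W=\mathbb F^5\oplus(\mathbb F^5)^*$, with basis $\varepsilon_i,\varepsilon_i^*$ and the natural action of $\mathrm{GL}_5(\mathbb F)$. Then $\mathrm{GL}(W)\wr S_4$ acts on $W^4=\mathbb F^{40}$. Write $\hat s=s_A$ and $K=K(\mathrm{GL}_{40}(\mathbb F))$. Let $h_i\in\mathrm{GL}_5(\mathbb F)$ change the sign of coordinate $i$.

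**Lemma 4.** *There is a homomorphism $\sigma:\mathrm{SL}_5(\mathbb F)\to K$ such that $\sigma(st)=\langle\hat s\rangle\langle\hat t\rangle$ whenever $s,t\in \mathrm{GL}_5(\mathbb F)$ are involutions and $st$ has order 3. Moreover, $\sigma(h_1h_2)=\langle\widehat{h_1h_2}\rangle$.*

*Proof.* Consider the subgroup generated by the $\langle\hat s\rangle$ for involutions $s\in\mathrm{GL}_5(\mathbb F)$. It maps onto a subgroup of $\mathrm{GL}_5(\mathbb F)$ containing $\mathrm{SL}_5(\mathbb F)$. By Lemma 3, an element with image $g$ conjugates $\langle\hat t\rangle$ to $\langle\widehat{gtg^{-1}}\rangle$. So the kernel is central, and (S) gives a unique splitting $\sigma$ over $\mathrm{SL}_5(\mathbb F)$. Uniqueness implies $\langle\hat s\rangle\sigma(g)\langle\hat s\rangle=\sigma(sgs)$.

If $g=st$ has order 3, then $t=gsg^{-1}$ and $sgs=g^{-1}$. Therefore
$$\langle\hat s\rangle\langle\hat t\rangle=\langle\hat s\rangle\sigma(g)\langle\hat s\rangle\sigma(g)^{-1}=\sigma(g^{-2})=\sigma(g).$$
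Finally, take a 3-cycle $g$ with $gh_1g^{-1}=h_2$. The same computation gives $\langle\hat h_1\rangle\langle\hat h_2\rangle=\sigma(h_1gh_1g^{-1})=\sigma(h_1h_2)$. ∎

### 5.2 Recovering a ring inside a group

Write $[g,h]=ghg^{-1}h^{-1}$. A *family* in a group is a tuple $a=(a_{ij})$ indexed by distinct $i,j\in\{1,\dots,5\}$. Families $a,b$ are *compatible* if $a_{ij}$ commutes with $b_{kl}$ whenever $j\ne k$ and $i\ne l$. Fix a family $\iota$. Call $a$ *admissible* if
$$[a_{ij},\iota_{jk}]=a_{ik}=[\iota_{ij},a_{jk}]\qquad\text{for distinct }i,j,k.$$

**Lemma 5.** *Consider a set of admissible families that contains $\iota$, and in which any two members, equal or not, are compatible. It is contained in an associative ring of families with identity $\iota$ and operations*
$$(a+b)_{ij}=a_{ij}b_{ij},\qquad(ab)_{ik}=[a_{ij},b_{jk}].$$

*Proof.* By Zorn's lemma, enlarge the set to a maximal such set $\mathcal R$. We use the following identity. If $g$ commutes with $g''$, and $[g',g'']$ commutes with both $g''$ and $[g,g']$, then
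$$[g,[g',g'']]=[[g,g'],g''].\tag{3}$$
Indeed, put $p=[g,g']$ and $q=[g',g'']$. Then $gqg^{-1}=[pg',g'']=q[p,g'']$, and $q$ commutes with $[p,g'']$.

Let $a,b,c\in\mathcal R$. Applying (3) to $a_{ij},\iota_{jk},b_{kl}$ shows that $ab$ does not depend on the middle index.

A family compatible with $a$ and $b$ is compatible with $ab$: choose the middle index outside the at most four indices involved. Hence $ab$ is compatible with all members of $\mathcal R$, and with all products of two members, including itself.

Now (3), applied to $a_{ij},b_{jk},c_{kl}$, gives $[a_{ij},(bc)_{jl}]=[(ab)_{ik},c_{kl}]$. Taking $c=\iota$ or $a=\iota$ shows that products are admissible. So they lie in $\mathcal R$, and multiplication is associative.

The identities $[gg',h]=g[g',h]g^{-1}[g,h]$ and $[g,hh']=[g,h]\,h[g,h']h^{-1}$, together with compatibility, give both distributive laws. They also show that sums and negatives are admissible. These are clearly compatible with $\mathcal R$ and with themselves, so they lie in $\mathcal R$. Addition is commutative by compatibility. ∎

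### 5.3 The group of a scheme

Let $\Pi$ be a scheme. The group $\Gamma(\Pi)$ has a generator $g^e$ for each $g\in\mathrm{GL}_{40}(\mathbb F)$ with $g^2=1$, each context $(I,S)$ and each subset $e\subseteq S$. Its relations are:

- **(R1)** $g^eh^e=(gh)^e$ if $gh=hg$.
- **(R2)** $g^eg^{e'}=g^{e\cup e'}$ and $g^eh^{e'}=h^{e'}g^e$, for disjoint $e,e'$ in one context.
- **(R3)** $g^e=g^{e'}$ if $e$ belongs to the empty context or a singleton context, and $e'$ is its preimage in a context containing those variables.
- **(R4)** $g^eh^{e'}=h^{e'}g^e$ for arbitrary $e,e'$, if $(1-g)(1-h)=(1-h)(1-g)=0$.

Take a realization of $\Pi$ and a fresh site. Interpret $g^e$ as the following sign. Measure the test of its context. If the outcome is in $e$, measure $g$ on the fresh site; otherwise output 1.

All the relations are then valid. For (R1) and (R2), measure the context and then a common eigenbasis of the matrices that are active. For (R3), two tiles with different values either have exclusive control tiles or lie in different eigenspaces of $g$.

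For (R4), measure the fresh site first, in a common eigenbasis of $g$ and $h$. At most one of the two has value $-1$. If one does, measure the context attached to it. The resulting functions are $\approx$ to $g^e$ and $h^{e'}$ for the same reason as in (R3).

**Lemma 6.** *There are maps $\xi_{ij}:R(\Pi)\to\Gamma(\Pi)$, for distinct $i,j\le5$, such that*
$$\xi_{ij}(a+b)=\xi_{ij}(a)\xi_{ij}(b),\qquad \xi_{ik}(ab)=[\xi_{ij}(a),\xi_{jk}(b)]\quad(i,j,k\text{ distinct}),$$
*and $\xi_{ij}(a)$ commutes with $\xi_{kl}(b)$ when $j\ne k$ and $i\ne l$. For the indicator $1_e$ of a subset of a context,*
$$\xi_{ij}(1_e)=\hat s^{\,e}\,\hat t^{\,e},\qquad t=s(1+E_{ij}),\tag{4}$$
*where $E_{ij}$ is a matrix unit and $s$ may be either $h_i$ or $h_j$.*

*Proof.* By (R1), $\langle g\rangle\mapsto g^e$ defines a homomorphism $\kappa_e:K\to\Gamma(\Pi)$. For a context $(I,S)$ and $b\in\mathbb F^S$, put
$$\xi_{ij}(b)=\prod_{\omega\in S}\kappa_{\{\omega\}}\bigl(\sigma(1+b(\omega)E_{ij})\bigr).$$
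By (R2), these elements satisfy the stated relations within each context. By (R3), the families of 1 and of each variable do not depend on the context. Lemma 4 gives (4).

It remains to check compatibility between contexts, and it suffices to treat indicators. Suppose $j\ne k$ and $i\ne l$.

- If $j\ne l$, use (4) with $h_j$ and $h_l$. The matrices $1-s$ and $1-t$ lie in $\mathrm{span}(E_{jj},E_{ij})$ for the first element, and in $\mathrm{span}(E_{ll},E_{kl})$ for the second. These spaces annihilate each other on both sides, as do their transposes. So (R4) applies.
- If $j=l$ and $i\ne k$, use $h_i$ and $h_k$. The same argument applies to $\mathrm{span}(E_{ii},E_{ij})$ and $\mathrm{span}(E_{kk},E_{kl})$.
- If $(i,j)=(k,l)$, write $\xi_{ij}(b)=[\xi_{im}(b),\xi_{mj}(1)]$ and use the first two cases.

Apply Lemma 5 with $\iota=\xi(1)$. The maps from the rings $\mathbb F^S$ to $\mathcal R$ are homomorphisms that agree on variables. So they induce a homomorphism $R(\Pi)\to\mathcal R$. ∎

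For each noncommutative polynomial $\theta$, fix a *standard word* for $\xi_{ij}(\theta)$. Build it from (4) by products and commutators, using only empty and singleton contexts. As a word in signs, it depends only on the fresh site and on the observables assigned to the variables of $\theta$.

Two nonempty words that are equal in $\Gamma(\Pi)$ are connected by error-free steps. These use (R1)–(R4) and the valid relations $gg=\mathbf 1$ and $\mathbf 1g=g=g\mathbf 1$ for signs $g$. **The number of steps depends on $\Pi$ and the words, but not on the realization.**

## 6. A catalyst for tensor powers

### 6.1 Identities on one site

Let $\Pi_0$ have as variables all diagonalizable matrices in $M_{40}(\mathbb F)$. For every commuting set it has a context, whose set $S$ is the joint spectrum. This scheme is realized on any site.

Identify an idempotent $e$ on $W$ with the idempotent on $W^4$ that is $e$ in the coordinates of $A$ and 0 elsewhere. Then $\widehat{1+e}=1+e$ is an involution. So Lemma 3 gives, in $R(\Pi_0)$,
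$$\hat s\,e\,\hat s=(ses)\tag{5}$$
for every involution $s$ on $W$. The right side denotes a single variable.

Give $W$ the symmetric bilinear form that pairs $\varepsilon_i$ with $\varepsilon_i^*$. It is preserved by $\mathrm{GL}_5(\mathbb F)$. For $S\subseteq\{1,\dots,5\}$, let $\Omega_S$ be the orthogonal projection onto the span of $\varepsilon_i,\varepsilon_i^*$ for $i\in S$. Let $f,f',b_0,b_1$ be the orthogonal projections onto the respective vectors
$$\varepsilon_1+\varepsilon_1^*,\qquad\varepsilon_2+\varepsilon_2^*,\qquad\varepsilon_1+\varepsilon_2+\varepsilon_2^*,\qquad\varepsilon_1+\varepsilon_3+\varepsilon_3^*.$$
Each vector has square norm 2. The first has inner product 1 with each of the last two, and the last two are orthogonal. Since $2\cdot2=1$ in $\mathbb F$, we have the matrix identities $fb_if=f$, $b_ifb_i=b_i$ and $b_0b_1=b_1b_0=0$.

With $s=h_2$ and $t=h_2(1+E_{12})$, define the *catalyst word*
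$$c=f\cdot\Omega_1\,\hat s\,\hat t\,\Omega_2\cdot f'\,\hat t\,\hat s\,f .$$

**Lemma 7.** *The identities $fb_0f=f$, $b_0fb_0=b_0$ and $c=f$ hold in $R(\Pi_0)$.*

*Proof.* As matrices, $(1+f)b_0(1+f)=(1+b_0)f(1+b_0)$. By (5), this also holds in $R(\Pi_0)$. Expanding gives
$$\eta:=fb_0f-f=b_0fb_0-b_0,$$
so $f\eta=\eta=b_0\eta$.

Let $r\in\mathrm{GL}_5(\mathbb F)$ exchange coordinates 2 and 3. Then $\hat rf=f$ is a context relation, so $\hat r\eta=\eta$. By (5), $b_1\eta=\hat rb_0\hat r\eta=\eta$. Hence $\eta=b_0b_1\eta=0$.

Finally, $f\Omega_1=f$ and $\Omega_2f'=f'$ are context relations, and $\hat s\hat tf'\hat t\hat s=b_0$ by (5). So $c=fb_0f=f$. ∎

### 6.2 The catalyst lemma

The next lemma says that an identity between words survives tensor products after multiplication by $c$.

**Lemma 8.** *Let $u,v$ be words that are equal in $R(\Pi)$. Suppose that some context restricts each of their letters to $\{0,1\}$ or to $\{\pm1\}$. Then there is a multiplicative scheme $\Pi^+$, containing these letters and new copies of the letters of $c$, in whose ring*
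$$(u-v)\,c=0.$$
*Every realization of $\Pi$, together with a fresh site, gives a realization of $\Pi^+$. In it, the letters of $u,v$ keep their observables, and the letters of $c$ are the given matrices on the fresh site.*

*Proof.* The variables of $\Pi^+$ are:

- the letters $a$ of $u$ and $v$;
- the generators of $\Gamma(\Pi)$, among which those of the empty context include $\hat s,\hat t$;
- the matrices $\Omega_S,f,f'$ on the fresh site;
- for each $\{0,1\}$-valued letter $a$ and each $i\ne j$, a variable $q_{aij}$. It is realized by measuring $a$ and then the matrix $a\Omega_i+\Omega_j$.

Impose the following equations.

1. The relations of $\Gamma(\Pi)$, and $g^2=1$ for each of its generators $g$.
2. Each letter $a$ commutes with the uncontrolled matrices on the fresh site. Also $\Omega_S\Omega_{S'}=\Omega_{S\cap S'}$.
3. For either factor $g$ in (4): $g\Omega_S=\Omega_Sg$ if $i,j\in S$, and $g\Omega_k=\Omega_kg=\Omega_k$ if $k\notin\{i,j\}$.
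4. For a $\pm1$-valued letter $a$: $\Omega_i\,\hat h_i^{\{a=-1\}}=a\Omega_i$.
5. For a $\{0,1\}$-valued letter $a$, with $q=q_{aij}$: $q\Omega_j=\Omega_j$ and $\Omega_iq=a\Omega_i$. Also $q$ commutes with the factors in (4) for $e=\{a=1\}$, and $a\Omega_ig=a\Omega_i$ for the factors $g$ with $e=\{a=0\}$.

These are equations between words, so $\Pi^+$ is multiplicative. The equations in item 1 are valid by §5.3. Each of the others involves at most one context of $\Pi$. For every outcome of that context, it is an identity between commuting matrices. So it is valid by control.

The group $\Gamma(\Pi)$ maps to the units of $R(\Pi^+)$. For $r\in R(\Pi)$, put $\{r\}_{ij}=\Omega_i\,\xi_{ij}(r)\,\Omega_j$. We claim that for each letter $a$,
$$\{a\}_{ij}=a\{1\}_{ij}.\tag{6}$$
If $a$ is $\pm1$-valued, put $g=\hat h_i^{\{a=-1\}}$. By (4) and (R2), $\xi_{ij}(a)=g\,\xi_{ij}(1)\,g$. Since $\Omega_ig=a\Omega_i$ and $g\Omega_j=\Omega_j$, we get (6).

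If $a$ is $\{0,1\}$-valued, item 5 gives
$$a\{1\}_{ij}=a\Omega_i\,\xi_{ij}(1-a)\,\xi_{ij}(a)\,\Omega_j=\Omega_i\,q\,\xi_{ij}(a)\,\Omega_j=\Omega_i\,\xi_{ij}(a)\,q\,\Omega_j=\{a\}_{ij}.$$

Next, let $a$ be a letter or 1, and let $y$ be a possibly empty word in the letters. We claim that for distinct $i,j,k$,
$$\{ay\}_{ik}=\{a\}_{ij}\{y\}_{jk}.\tag{7}$$
By induction on $y$, the element $\xi_{jk}(y)$ can be written using factors from (4) that avoid the index $i$. So it satisfies $\Omega_i\xi_{jk}(y)=\Omega_i$, and it commutes with $\Omega_{\{i\}^c}$. Likewise $\xi_{ij}(a)\Omega_k=\Omega_k$, and $\xi_{ij}(a)$ commutes with $\Omega_{\{i,j\}}$.

Multiply the identity
$$\xi_{ij}(a)\,\xi_{jk}(y)=\xi_{jk}(y)\,\xi_{ik}(ay)\,\xi_{ij}(a)$$
by $\Omega_i$ on the left and $\Omega_k$ on the right. The right side becomes $\{ay\}_{ik}$. On the left side we may insert $\Omega_{\{i,j\}}\Omega_{\{i\}^c}=\Omega_j$ between the two factors. This proves (7).

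The letters commute with every $\{1\}_{ij}$. So (6) and (7) give $\{y\}_{ij}=y\{1\}_{ij}$ for all words $y$, by induction. Since $u=v$ in $R(\Pi)$, we obtain $(u-v)\{1\}_{12}=0$. Finally, $c$ begins with $f\{1\}_{12}$, and $f$ commutes with the letters. ∎

## 7. Proof of Proposition B

Fix a configuration of size at most $2^n$, where $n=16^L$. We construct realizations of three schemes, called *base*, *step* and *top*. Each scheme consists of the finitely many variables and equations used below. The realizations depend on the configuration, on $n$ and on $X$, but **the schemes do not**. All newly introduced sets of sites are fresh and mutually disjoint.

### Step 1. A chain of catalysts

Take sets of sites $N_0,\dots,N_L$ with $|N_t|=16^t$. Let $C_t$ be the word $c$ with each letter replaced by its tensor power on $N_t$. Let $V_t=f^{\otimes N_t}$. Let $U_t=V_0\otimes\dots\otimes V_{t-1}$, regarded as one observable, with $U_0=\mathbf 1$. Define
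$$\theta_t=(C_t-V_t)\,U_t .$$
This is the same formal polynomial for every $t$. By Lemma 7, $\theta_0=0$ in the ring of the *base scheme*, which is $\Pi_0$ with an extra variable $U_0$.

Let $\Pi_1$ consist of 16 commuting copies of $\Pi_0$. Add, for each letter $a$ of $c$, a variable equal to the product of its 16 copies, restricted to $\{0,1\}$ or $\{\pm1\}$ as appropriate. In $R(\Pi_1)$ these product variables satisfy $c=f$. Apply Lemma 8 to this identity.

Split $N_t$ into blocks of 16 sites, and give each block one site of $N_{t-1}$ as its fresh site. Tensoring the resulting realizations of $\Pi_1^+$ gives a realization in which the identity of Lemma 8 reads $(C_t-V_t)C_{t-1}=0$. The *step scheme* is $\Pi_1^+$ with the valid equation $U_t=V_{t-1}U_{t-1}$ imposed. In its ring,
$$\theta_t=-(C_t-V_t)\,\theta_{t-1}.\tag{8}$$

### Step 2. Registers

We now build the *top scheme*. Take four *registers* $x,y,k,l$, each consisting of $n$ sites.

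The *label test* of a register measures every site in a common eigenbasis of $b_0$ and $b_1$. If each site lies in the range of $b_0$ or of $b_1$, the resulting bit string is a *label* in $\mathbb Z/2^n$. Otherwise the label is $*$. We denote a register and its label by the same letter. Identify $I$ and $\{0,\dots,d-1\}$ with subsets of $\mathbb Z/2^n$.

For an $\mathbb F$-valued function $\varphi$ of some of the labels, let $\lfloor\varphi\rfloor$ be the corresponding observable on the product of those label tests. For a register $R$, put $J_R=f^{\otimes R}$. The following equations are valid, and we impose those that we use:

- pointwise identities among functions of labels;
- $J_R^2=J_R$;
- commutation of observables on disjoint sites.

Call the variables $\lfloor\varphi\rfloor$, $J_R$, and the four variables introduced at the start of Step 4, *data variables*. They commute with the letters of $C_L$. For polynomials in the data variables, write $r\equiv r'$ if $(r-r')C_L=0$. This relation respects sums and products.

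Let $\psi$ be a $\mathbb Z/2^n$-valued function of the labels of the registers other than $R$. Put $Y=\lfloor 1_{R=\psi}\rfloor$. We can arrange, by adding a fixed finite scheme, that
$$J_R\,Y\,J_R\equiv J_R,\qquad Y\,J_R\,Y\equiv Y.\tag{9}$$

To do so, apply Lemma 8 to each of $fb_0f=f$ and $b_0fb_0=b_0$. The scheme $\Pi_0$ has its standard realization, and a second one obtained by conjugating all matrices by $\hat r$ from Lemma 7. The second keeps $f$ and replaces $b_0$ by $b_1$.

Fix a tile of the label tests of the other three registers. At the $\nu$-th site of $R$, use the first or second realization according to the $\nu$-th bit of $\psi$. Use the $\nu$-th site of $N_L$ as the fresh site in Lemma 8. Tensor over $\nu$, and then control over the fixed tile.

This realizes $\Pi_0^+$. The observables for $f$, $b_0$ and the letters of $c$ are $\approx$ to $J_R$, $Y$ and the letters of $C_L$, respectively. Imposing these equalities gives (9). We use (9) for only seven pairs $(R,\psi)$.

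### Step 3. Summation

Put $J=J_kJ_l$. Let $\varphi(x,y,k)$ vanish when $k=*$, and put $M(x,y)=\sum_k\varphi(x,y,k)$. We claim that
$$J\lfloor\varphi\rfloor J\equiv\lfloor M\rfloor J.\tag{10}$$

By (9), if $R\in\{k,l\}$ and $\zeta$ does not involve $R$, then $J\lfloor\zeta\,1_{R=\psi}\rfloor J\equiv J\lfloor\zeta\rfloor J$.

Suppress $x,y$ from the notation. A function on $\mathbb Z/2^n$ with sum zero is a difference of partial sums. So we may write
$$\varphi(k)=M\,1_{k=0}+\chi(k)-\chi(k-1),$$
where all terms vanish at $*$. For $a\in\{0,1\}$ we have $\chi(k-a)\,1_{l=k-a}=\chi(l)\,1_{k=l+a}$. Here the functions $\psi$ defining the indicators may be extended arbitrarily to the label $*$. Therefore
$$J\lfloor\chi(k-a)\rfloor J\equiv J\lfloor\chi(l)\rfloor J.$$
The right side does not depend on $a$, so the two $\chi$ terms cancel. The remaining term gives $\lfloor M\rfloor J$. This proves (10).

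### Step 4. A large event factors through a small one

Define $E$ by measuring the label $x$, and then the indicator of $e_x$ on a fixed test containing $e_x$. Its value is 0 if $x\notin I$. Define $E'$ in the same way from the label $y$.

For $x,y\in I$ and $0\le k<d$, let $F(x,k)$ and $B(y,k)$ be the $k$-th coordinates of $\lambda_x$ and $u_y$. Set them to 0 otherwise. Put
$$M(x,y)=\sum_kF(x,k)B(y,k),\qquad \mu=1_{M\ne0},\qquad \delta=\lfloor1_{x=y\in I}\rfloor.$$
Thus $M(x,y)=\lambda_x(u_y)$ on $I\times I$.

Define $E_\mu$ by measuring both labels, and then measuring the indicator of $e_x$ only if $\mu=1$; otherwise output 0. Define $E'_\mu$ likewise with $e_y$. The equations
$$E_\mu=E\lfloor\mu\rfloor,\qquad E'_\mu=\lfloor\mu\rfloor E',\qquad E_\mu\lfloor M\rfloor E'_\mu=E_\mu\delta$$
are valid by control. For the third, if $\mu=1$ and $x\ne y$, then $e_x,e_y$ are orthogonal, and we measure a test containing their union. It follows that
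$$E\lfloor M\rfloor E'=E\delta.\tag{11}$$
The equation $E\delta=\delta E$ is also valid.

Now evaluate
$$Z=\delta\,E\,J_y\;J\lfloor FB\rfloor J\;J_x\,E'\,\delta$$
in two ways. By (10), (11) and (9),
$$Z\equiv\delta J_y\,E\lfloor M\rfloor E'\,J_xJ\delta=(\delta J_y\delta)\,E\,(\delta J_x\delta)\,J\equiv E\delta J=:p.$$
On the other hand, $J_y$ commutes with $\lfloor F\rfloor$, and $J_x$ commutes with $\lfloor B\rfloor$. So $Z=aqb$, where
$$a=\delta EJ\lfloor F\rfloor,\qquad q=J_xJ_yJ_l\lfloor1_{0\le k<d}\rfloor,\qquad b=\lfloor B\rfloor JE'\delta.$$
Thus $r=p-aqb$ satisfies $rC_L=0$. Put $U=V_L\otimes U_L$ and impose $U=V_LU_L$. Then $r\theta_L=-rU$.

Introduce $\{0,1\}$-valued variables $P=pU$ and $Q=qU$. These equations are valid, because the factors of each product are jointly measured. This completes the top scheme. In its ring,
$$P=aQb-r\,\theta_L.\tag{12}$$

Each of $f,b_0,b_1$ has rank 2 on $\mathbb F^{40}$. So each given label other than $*$, and each event $J_R=1$, has probability $20^{-n}$. Hence
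$$\frac{\Pr[P=1]}{\Pr[Q=1]}=\frac{20^{-4n}\Pr[U=1]\sum_xw(e_x)}{20^{-4n}\Pr[U=1]\;d}\ \ge\ \rho.\tag{13}$$

### Step 5. A short derivation

Apply §5.3 to all the realizations above, using one common fresh site. The standard word for $\xi_{ij}(\theta_t)$ is the same word in signs in each realization where it occurs.

We claim that it can be rewritten to $\mathbf 1$ in $O(2^t)$ error-free steps, for all $i\ne j$. For $t=0$, use the base scheme. For $t>0$, equation (8) and Lemma 6 let us rewrite it in $O(1)$ steps to the commutator word
$$[\xi_{im}(V_t-C_t),\ \xi_{mj}(\theta_{t-1})].$$
The inverse of a word in signs is its reversal, and the mirror image of a step is a step. So we may rewrite both occurrences of the second word to $\mathbf 1$. What remains cancels in $O(1)$ steps. The lengths therefore satisfy $\ell_t\le2\ell_{t-1}+O(1)$, which proves the claim.

Let
$$z=\widehat{h_1h_2}^{\ \{P=1\}}.$$
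The matrix $h_1h_2$ is a product of elementary matrices. By Lemma 4, $z$ is therefore a fixed product of elements $\xi_{ij}(P)$. By (12), each of these is a product of two commutators:
$$\xi_{ij}(P)=\bigl[[\xi_{im}(a),\xi_{mm'}(Q)],\ \xi_{m'j}(b)\bigr]\cdot\bigl[\xi_{im}(-r),\ \xi_{mj}(\theta_L)\bigr].$$

Rewrite the words for $\theta_L$ to $\mathbf 1$. By (4), $\xi_{mm'}(Q)$ consists of two letters controlled by $\{Q=1\}$. Replace each such letter by $\mathbf 1$, in a step of error at most $\Pr[Q=1]$. The rest cancels.

Reading this process backwards, we obtain a derivation of $z$ of length $O(2^L)=O(n^{1/4})$. Its total error is at most $\beta\Pr[Q=1]$, for an absolute constant $\beta\ge1$.

### Step 6. Amplification

The $(-1)$-eigenspace of $\widehat{h_1h_2}$ has dimension 8. So $\pi:=\Pr[z=-1]=\Pr[P=1]/5$, and $0<\pi\le1/5$.

Put $N=\lceil1/\pi\rceil\le2/\pi$. Take $N$ disjoint copies of all sites in the derivation. Replace each letter by the tensor product of its $N$ copies, and each test by the product test. This is a derivation of the same length. By the union bound and (13), its total error is at most
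$$N\beta\Pr[Q=1]\le10\beta/\rho.$$
Its last letter equals $-1$ with probability
$$\tfrac12\bigl(1-(1-2\pi)^N\bigr)\ge\tfrac12(1-e^{-2})>0.43.$$
With $\rho=100\beta$, the gain exceeds $1/4$. ∎

## 8. Proof of Theorem 1

The set in Theorem 1 is r.e., since $\Theta(G)>k_0$ exactly when $\alpha(G^{\boxtimes n})>k_0^n$ for some $n$.

For hardness, take the solvable group $\Lambda=\langle g_1,\dots,g_m\mid r_1,\dots,r_{m'}\rangle$ given by (K) for the halting set. Given a nonempty word $w$, we construct a weighted graph $X_w$ that is inconsistent if and only if $w=1$ in $\Lambda$.

### A system of triples

Let $\Delta=(\mathbb Z_2\wr\Lambda)\wr S_{m+1}$, with coordinates $0,\dots,m$. This group is virtually solvable. Consider the following set $\mathcal S$ of involutions in $\Delta$:

- $t$, the lamp at the identity of $\Lambda$, placed in coordinate 0;
- the transpositions $s_i=(0\ i)$;
- the conjugates $s_i'$ of $s_i$ by $g_i$ placed in coordinate 0.

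The element $a_i=s_i's_i$ is $g_i$ in coordinate 0 and $g_i^{-1}$ in coordinate $i$. Each $r_j(a)$ is trivial in coordinate 0, and is a power of $g_i$ in coordinate $i$. So it commutes with $t$ and with every $a_i$. Also, $w(a)\,t\,w(a)^{-1}$ is the lamp at $w$.

We build a finite set of symbols and a list of triples of distinct symbols. They present a group in which every symbol is an involution and every triple has product 1. Each symbol has a *value* in $\Delta\wr S_4$, given by an explicit word.

Start with symbols $y_s$ of value $s_A$, for $s\in\mathcal S$. For a word $v$ in $\mathcal S$, let $y_v$ be the corresponding product of symbols. Iterating Lemma 3 with fresh auxiliary symbols produces a symbol $y_{v,s}$ of value $(vsv^{-1})_A$. It also produces triples, whose values are Klein triples, that imply $y_{v,s}=y_vy_sy_v^{-1}$. Use this as follows.

1. For every $v=[r_j(a),a_i]$ and every $s\in\mathcal S$, identify $y_{v,s}$ with $y_s$.
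2. For every $v=r_j(a)$, identify $y_{v,t}$ with $y_t$.
3. Using fresh symbols, add the triple $\{y_t,\ y_{w(a),t},\ z\}$. The value of the new symbol $z$ is the product of the other two values.

Identified symbols have equal values. So each triple still consists of distinct symbols. The construction is computable from $w$.

*If $w=1$, then $z=1$ in the presented group.* By item 1, each $[y_{r_j(a)},y_{a_i}]$ is central in the subgroup generated by the $y_s$. Since $w$ is a product of conjugates of relators and their inverses, $y_{w(a)}$ is a product of elements $y_{r_j(a)}^{\pm1}$ and central elements. By item 2, it commutes with $y_t$. Hence $z=1$.

*If $w\ne1$, then the values of every triple form a Klein triple.* For the last triple, this holds because the lamps at 1 and at $w$ are distinct and commute.

### The graph

Let $X_w$ be the disjoint union of $H_1,\dots,H_{m_0}$ and the following weighted graph.

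- Each symbol $y$ has two adjacent vertices $(y,\pm1)$, of weight $1/2$.
- Each triple has four pairwise adjacent vertices of weight $1/4$, one for each assignment of values $\pm1$ with product 1.
- The vertex $(y,\beta)$ is adjacent to every such assignment that gives $y$ the value $-\beta$.

A clique in this last graph meets at most one symbol and at most one triple. If it contains both vertices of a symbol, it contains no triple vertex. If it contains one, it contains at most two triple vertices. So the maximum clique weight in $X_w$ is 1.

Put $k_0=m_0!$, and let $G_w$ be the graph given by Lemma 1. Then $\alpha(G_w)=k_0$.

### The case $w=1$

Suppose $X_w$ is consistent. On one site, each symbol defines a sign, and each triple defines a test jointly measuring its three signs. Since $z=1$ in the presented group, there is an error-free derivation of $z$. Its gain is $\Pr[z=-1]=1/2$, which contradicts Theorem 2. By Lemma 1, $\Theta(G_w)>k_0$.

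### The case $w\ne1$

Put $\Delta^*=\Delta\wr S_4$. Assign to each vertex $v$ of $X_w$ an idempotent $\pi_v\in\mathbb F[\Delta^*]\otimes M_{k_0}(\mathbb F)$ as follows.

- To $(y,\beta)$, assign $(1+\beta\bar y)/2$, where $\bar y$ is the value of $y$.
- To an assignment of a triple, assign the product of its three such idempotents.
- To $e\in H_d$, assign the matrix $e\otimes I_{k_0/d}$.

Adjacent vertices receive idempotents with product zero in both orders. Each $\pi_v$ is supported on a subgroup $L_v$ of order 1, 2 or 4. Its rank on $\mathbb F[L_v]\otimes\mathbb F^{k_0}$ is $p(v)\,|L_v|\,k_0$.

Take a packing, padded to a common domain of $n$ sites. By tensor products, its tiles $\tau$ give pairwise orthogonal idempotents $\pi_\tau$, supported on finite subgroups $L_\tau$ of the virtually solvable group $(\Delta^*)^n$. Put $\Sigma=\bigcup_\tau L_\tau$, and choose $\Phi$ as in (A).

The set $L_\tau\Phi$ is a union of cosets of $L_\tau$. So the image of $\pi_\tau$ on $\mathbb F[L_\tau\Phi]\otimes\mathbb F^{k_0^n}$ has dimension
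$$w(\tau)\,|L_\tau\Phi|\,k_0^n\ \ge\ w(\tau)\,|\Phi|\,k_0^n,$$
where $w(\tau)$ is the weight of the tile. These images are linearly independent, and they all lie in $\mathbb F[\Sigma\Phi]\otimes\mathbb F^{k_0^n}$. Hence the packing has weight at most $|\Sigma\Phi|/|\Phi|\le1+\epsilon$.

Since $\epsilon$ is arbitrary, $X_w$ is consistent, and $\Theta(G_w)=k_0$. This proves Theorem 1. ∎

*Proof of the Corollary.* Part 1 follows from $R_{\max}(\overline G\to\mathcal K_{k_0})=\log\Theta(G)/\log k_0$ [F, §8]. A bound as in part 2 would decide the set in Theorem 1.

For part 3, the theory refutes $\Theta(G)=\alpha(G)$ whenever that statement is false, because a finite code witnesses this. By consistency, it proves only true instances. If it proved all true instances, enumerating its proofs would decide the set in Theorem 1. ∎
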